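\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\Hy{\mathbb{H}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\PMod{\operatorname{PMod}}
\newcommand\dev{\operatorname{dev}}
\newcommand\mC{\mathcal{C}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Convex cocompact surface subgroups]{Convex cocompact surface subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping class group of a surface contains a convex cocompact closed surface subgroup if and only if the surface has complexity at least two. In particular, for every $g\ge2$ there is a closed surface bundle over a surface which has fiber of genus $g$ and word--hyperbolic fundamental group, and every braid group on at least four strands contains a purely pseudo-Anosov surface subgroup. By contrast, purely loxodromic subgroups of right-angled Artin groups are free. The main step is the construction of a closed quasi-Fuchsian surface in the figure--eight knot complement which carries no non--filling loop of the fiber.
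\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview}
Kim and Koberda \cite{KK} compared the action of a right-angled Artin group $A(\Gamma)$ on its extension graph $\Gamma^e$ with the action of a mapping class group $\Mod(S)$ on the curve graph $\mC(S)$. One entry of their dictionary is noticeably unbalanced. They proved that every purely loxodromic subgroup of $A(\Gamma)$ is free. The matching entry for $\Mod(S)$ is Bowditch's finiteness theorem for one--ended purely pseudo-Anosov subgroups, which does not say whether such subgroups exist.

Behind this entry lies a well--known problem. Farb and Mosher \cite{FM} introduced convex cocompact subgroups of $\Mod(S)$ and asked whether such a subgroup can be a \emph{surface group}, by which we always mean the fundamental group of a closed orientable surface of genus at least two. For closed $S$, this is equivalent to asking for an $S$--bundle over a closed surface whose fundamental group is word--hyperbolic. See \cite{Reid} for a survey. In this article we settle the question for every $S$.

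Leininger and Reid \cite{LReid} constructed surface subgroups in which, up to conjugacy and powers, only one element fails to be pseudo-Anosov. Leininger and Schleimer \cite{LS} found non--equivariant quasiconvex hyperbolic planes in the thick part of Teichm\"uller space. The closest earlier work known to us is that of Kent and Leininger \cite{KL}, who constructed the first purely pseudo-Anosov surface subgroups. Their examples come from a type--preserving representation of the figure--eight knot group into the mapping class group of the thrice--punctured torus, and they pass by branched covers to closed surfaces of genus at least four. We neither use these examples nor address their convex cocompactness. Branched covers of a thrice--punctured torus cannot reach punctured spheres, the twice--punctured torus or the closed surface of genus two. In these cases, to our knowledge, even purely pseudo-Anosov surface subgroups were not known to exist.

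We also work with the figure--eight knot group, but through its standard embedding into the mapping class group of the twice--punctured torus. This embedding is far from type--preserving, since every non--filling loop of the fiber gives a reducible mapping class. Our task is to find a closed surface which misses all of these loops. Following an idea of Masters and Zhang \cite{MZ} and of Baker and Cooper \cite{BC}, we join cusped surfaces along geodesics and close them up with large polygons in the cusp. The new point is that the pieces, the polygons and the gluing can be chosen so that no non--filling geodesic is able to follow the surface.

\subsection{Summary of results}
Let $S=S_{g,n}$ be a connected orientable surface of genus $g$ with $n$ punctures and negative Euler characteristic. Its \emph{complexity} is $\xi(S)=3g-3+n$.

\begin{thm}\label{t:main}
The following are equivalent.
\begin{enumerate}
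\item $\xi(S)\ge2$.
\item $\Mod(S)$ contains a convex cocompact surface group.
\item $\Mod(S)$ contains a purely pseudo-Anosov subgroup which is not free.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:main}
\begin{enumerate}
\item For every $g\ge2$, there is an $S_g$--bundle over a closed surface of genus at least two whose fundamental group is word--hyperbolic.
\item For every $n\ge4$, the braid group $B_n$ contains a purely pseudo-Anosov surface group.
\end{enumerate}
\end{cor}

Both statements are deduced in Section~\ref{s:other} from the following result.

\begin{thm}\label{t:eight}
The figure--eight knot group contains a surface group in which every nontrivial element is loxodromic, and every nontrivial element lying in the fiber subgroup fills the fiber.
\end{thm}

Table~\ref{table} records the resulting comparison with right-angled Artin groups.

\begin{table}[ht]
\begin{center}
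\begin{tabular}{|p{5.8cm}|p{5.8cm}|}
\hline
$A(\Gamma)$, with $\Gamma$ connected & $\Mod(S)$, with $\xi(S)\ge2$\\ \hline
Purely loxodromic subgroups are free (\cite{KK}) & Some purely pseudo-Anosov subgroups are surface groups (Theorem~\ref{t:main})\\ \hline
$\Gamma^e$ is a quasi--tree (see \cite{KK}) & $\mC(S)$ contains a quasi--isometrically embedded orbit of a surface group (Theorem~\ref{t:main})\\ \hline
\end{tabular}
\end{center}
\caption{Purely loxodromic and purely pseudo-Anosov subgroups}\label{table}
\end{table}

\section{Preliminaries}
\subsection{Convex cocompactness}\label{ss:cc}
A finitely generated subgroup of $\Mod(S)$ is \emph{convex cocompact} if it has a quasiconvex orbit in Teichm\"uller space \cite{FM}. Equivalently, its orbit map to $\mC(S)$ is a quasi--isometric embedding \cite{Ham,KLshadows}. Its infinite order elements are then pseudo-Anosov. For closed $S$, a subgroup is convex cocompact if and only if the associated extension of $\pi_1(S)$ is word--hyperbolic \cite{FM,Ham}; see also \cite{MS}.

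Let $M$ be the mapping torus of a pseudo-Anosov homeomorphism of $S_{g,n}$. The Birman exact sequence embeds $\pi_1(M)$ into $\Mod(S_{g,n+1})$. The following theorem is due to Dowdall, Kent and Leininger \cite{DKL}; see also \cite{LRussell}, which treats arbitrary monodromy on surfaces of finite type.

\begin{thm}\label{t:dkl}
Every finitely generated, purely pseudo-Anosov subgroup of $\pi_1(M)\le\Mod(S_{g,n+1})$ is convex cocompact.
\end{thm}

\subsection{The figure--eight knot group}
Let $F$ be the fundamental group of the flat punctured torus $(\R^2\setminus\Z^2)/\Z^2$, and let $X$ be the metric completion of its universal cover. We call the points added in the completion \emph{vertices}. The space $X$ is CAT(0), and the geodesic $[u,v]$ between two vertices is a finite concatenation of saddle connections. The lifts to $X$ of the elements of $\mathrm{SL}_2(\Z)$ form a copy of the pure mapping class group $\PMod(S_{1,2})$, in which $F$ is the point--pushing subgroup.

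Put $f=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Let $G$ be the group of lifts of the maps $\pm f^m$, and let $G_0$ be the group of lifts of $\pm1$. The lifts of the powers of $f$ form the figure--eight knot group, which has index two in $G$.

Define $w_k\in\Z^2$ for $k\in\Z$ by
\[w_{-1}=(0,1),\qquad w_0=(1,0),\qquad w_{k+1}=w_k+w_{k-1}.\]
Then $f(w_k)=w_{k+2}$ and $w_{k-2}+w_{k+2}=3w_k$. An \emph{edge of height $k$} is a saddle connection in $X$ with holonomy $\pm w_k$. A \emph{triangle of level $k$} is a flat triangle in $X$ bounded by edges of heights $k$, $k+1$ and $k+2$. We call these its \emph{bottom}, \emph{middle} and \emph{top} edges. The \emph{parity} of a triangle is that of its level. The group $G_0$ acts simply transitively on the triangles of each level, and $G$ acts simply transitively on those of each parity.

The parallelograms spanned by $w_k$ and $w_{k+1}$, together with their diagonals, are the tetrahedra of the lifted monodromy triangulation of the knot complement \cite{FH}. In the hyperbolic structure, this triangulation is the tessellation of $\Hy^3$ by regular ideal tetrahedra, and $G$ acts on it isometrically. Thus vertices, edges and triangles can each be viewed both in $X$ and in $\Hy^3\cup\partial\Hy^3$.

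\subsection{Laminations and the Cannon--Thurston map}
Fix a complete hyperbolic metric of finite area on the punctured torus. The vertices are then also identified with the parabolic points in $\partial\Hy^2$. For each unoriented direction $\theta$, the lines of direction $\theta$ in $X$ which miss the vertices straighten to geodesics of $\Hy^2$. The closure of their union is a geodesic lamination $\lambda_\theta$. For rational $\theta$, it is the preimage of a simple closed geodesic.

We will use the following standard facts. A point of $\partial\Hy^2$ is an endpoint of at most two leaves of $\lambda_\theta$, and a vertex is an endpoint of none. If $\theta_i\to\theta$, then every Hausdorff limit of the $\lambda_{\theta_i}$ contains $\lambda_\theta$. Hence a limit of geodesics which do not cross $\lambda_{\theta_i}$ does not cross $\lambda_\theta$. We write $\lambda^\pm$ for the laminations given by the two eigendirections of $f$.

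\begin{thm}[\cite{ADP,Bow}]\label{t:ct}
There is a continuous $G$--equivariant map $\kappa\colon\partial\Hy^2\to\partial\Hy^3$ which is the identity on vertices and has the following properties.
\begin{enumerate}
\item If a geodesic $(a,b)$ does not cross $\lambda^+$, or does not cross $\lambda^-$, then $\kappa(a)=\kappa(b)$.
\item If $\kappa(a)=\kappa(a')$ for some $a'\ne a$, then $a$ is a vertex or an endpoint of a leaf of $\lambda^+$ or $\lambda^-$.
\end{enumerate}
\end{thm}

\section{Planes and non--filling geodesics}
\subsection{Cusp diagrams}
By a \emph{plane} we mean a hyperbolic plane in $\Hy^3$ which contains a triangle. Since six tetrahedra meet along each edge, a plane is a union of triangles.

The link of a vertex $p$ in the tessellation is an equilateral triangular lattice, which we call the \emph{cusp diagram} of $p$. Its points, unit segments and lines correspond to the edges, triangles and planes at $p$. We use the coordinates
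\[\{(x,y)\in\Z^2 : x\equiv y \bmod 2\}.\]
The six neighbors of a point are then obtained by the steps $(0,\pm2)$ and $(\pm1,\pm1)$, which we name N, S, NE, NW, SE and SW.

\begin{lem}\label{l:diagram}
Two adjacent triangles of a plane lie on opposite sides of their common edge in $X$. This edge is either the middle edge of both, or the top edge of one and the bottom edge of the other. In particular, each plane has a well--defined parity. Moreover, the coordinates in the cusp diagrams can be chosen as follows.
\begin{enumerate}
\item The height of an edge is its $y$--coordinate.
\item The lines of slope $1$ are even, the lines of slope $-1$ are odd, and the vertical line $x=c$ has the parity of $c$.
\item A triangle containing an edge $pq$ determines one direction at $p$ and one at $q$. These are matched by
\begin{align*}
&\mathrm{N}\leftrightarrow\mathrm{NE},\quad \mathrm{S}\leftrightarrow\mathrm{SW},\quad \mathrm{NW}\leftrightarrow\mathrm{SE}&&\text{if $pq$ has even height},\\
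&\mathrm{N}\leftrightarrow\mathrm{NW},\quad \mathrm{S}\leftrightarrow\mathrm{SE},\quad \mathrm{NE}\leftrightarrow\mathrm{SW}&&\text{if $pq$ has odd height}.
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
Let $pq$ have height $k$. Use the basis $w_k,w_{k-1}$, with $p=(0,0)$ and $q=(1,0)$. The table lists the six triangles $pqr$ in their cyclic order around $pq$.
\[
\begin{array}{c|cccccc}
r&(2,1)&(-1,-1)&(0,-1)&(1,-1)&(0,1)&(1,1)\\ \hline
\text{height}(pr)-k&2&1&-1&-2&-1&1\\
\text{height}(qr)-k&1&2&1&-1&-2&-1\\
\text{role of }pq&\text{bottom}&\text{bottom}&\text{middle}&\text{top}&\text{top}&\text{middle}
\end{array}
\]
Coplanar triangles are three columns apart, which proves the first assertions. The heights of the edges $pr$ show that height is an affine function on the cusp diagram, and this gives (1).

The vertical line through the point corresponding to $pq$ has the parity of $k$, and the two slanted lines through this point have different parities. Hence parallel slanted lines have the same parity. After possibly reflecting the $x$--coordinate, we obtain (2). The columns now read N, NE, SE, S, SW, NW if $k$ is even, and east and west are exchanged if $k$ is odd. Interchanging the two rows of heights gives (3).
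\end{proof}

The names of the directions are determined by relative heights and parities, so they are preserved by $G$.

\subsection{Saddle connections in a plane}
Let $\Pi$ be a plane. We call a vertex of $\Pi$ \emph{vertical} or \emph{slanted} according to the line which $\Pi$ traces in its cusp diagram. Two triangles of $\Pi$ which share their middle edge form a \emph{tile}. In $X$, a tile is a parallelogram spanned by $w_k$ and $w_{k+2}$, where $k$ has the parity of $\Pi$. A \emph{chord} of $\Pi$ is a side or a diagonal of a tile. With $k$ ranging over the integers having the parity of $\Pi$, the chords are the following:
\begin{equation}\label{e:chords}
\begin{array}{l|l|l}
&\text{direction}&\text{endpoints}\\ \hline
\text{side}&w_k&\text{one vertical, one slanted}\\
\text{middle edge}&w_{k+1}&\text{both slanted}\\
\text{other diagonal}&w_k+w_{k+2}&\text{both vertical}
\end{array}
\end{equation}
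The vectors $w_k$ and $w_k+w_{k+2}$, for $k\in\Z$, are pairwise non--parallel.

\begin{lem}\label{l:chords}
If $u$ and $v$ are vertices of $\Pi$, then the geodesic $[u,v]\subset X$ is a concatenation of chords of $\Pi$, and consecutive chords are not parallel.
\end{lem}

\begin{proof}
Every saddle connection is convex and separates $X$. By Lemma~\ref{l:diagram}, a shortest gallery of tiles from $u$ to $v$ is therefore an embedded convex polygon in $X$. So $[u,v]$ is a concatenation of saddle connections in this polygon.

Suppose one of them, say $\sigma$, is not a chord. Then $\sigma$ starts at a vertex of some tile and leaves that tile through the interior of a side $e$. Take the vertical endpoint of $e$ as the origin. Since the relation $w_{k-2}+w_{k+2}=3w_k$ is symmetric, we can choose linear coordinates in which the edges of $\Pi$ at the origin are
\[\ldots,\ (1,-1),\ e=(1,0),\ (2,1),\ (5,3),\ \ldots,\]
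and in which the initial tile is spanned by $(1,-1)$ and $(1,0)$. Then $\sigma$ starts at $(1,-1)$ or $(2,-1)$ and passes through $(t,0)$ for some $0<t<1$, so its first coordinate is decreasing. The edges $(2,1),(5,3),\ldots$ have slopes in $(0,1)$, and their far endpoints have first coordinate at least two. Hence $\sigma$ crosses all of them. This is impossible, as $\sigma$ lies in finitely many tiles.

Finally, distinct chords at one vertex of $\Pi$ are not parallel, since height is strictly monotone along every lattice line in a cusp diagram.
\end{proof}

\begin{lem}\label{l:pair}
Let $(a,b)$ be a geodesic of $\Hy^2$ which does not cross $\lambda_\theta$. Suppose that $\kappa(a)$ and $\kappa(b)$ are distinct points of $\partial\Pi$. Then $a$ and $b$ are the endpoints of a chord of $\Pi$ of direction $\theta$.
\end{lem}

\begin{proof}
By Theorem~\ref{t:ct}~(1), $\theta$ is not an eigendirection. A ray asymptotic to a leaf of $\lambda^\pm$ accumulates, in the punctured torus, on that entire lamination, and so it crosses $\lambda_\theta$. Hence neither $a$ nor $b$ is an endpoint of such a leaf. The vertices of $\Pi$ are dense in $\partial\Pi$, and they are the only vertices on $\partial\Pi$. It now follows from Theorem~\ref{t:ct}~(2) that there are vertices $u_i,v_i$ of $\Pi$ with $u_i\to a$ and $v_i\to b$ in $\partial\Hy^2$.

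Suppose $\kappa(a)$ or $\kappa(b)$ is not a vertex. Then the geodesic joining them in $\Pi$ crosses eleven sides of tiles, no two of which share an endpoint. For large $i$, the path of chords $[u_i,v_i]$ passes through an endpoint of each of these sides. After passing to a subsequence, all the paths $[u_i,v_i]$ contain a common subpath of ten chords. By Lemma~\ref{l:chords}, at least five of these chords are transverse to $\theta$. Lines of direction $\theta$ through their interiors give five distinct leaves of $\lambda_\theta$, each of which separates $u_i$ from $v_i$ for all $i$. One of these leaves has neither $a$ nor $b$ as an endpoint. It crosses $(a,b)$, a contradiction.

So $\kappa(a)$ and $\kappa(b)$ are vertices, and by Theorem~\ref{t:ct}~(2) so are $a$ and $b$. Every chord in $[a,b]$ must have direction $\theta$. By Lemma~\ref{l:chords}, there is only one such chord.
\end{proof}

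\subsection{Non--filling geodesics}
Choose pairwise disjoint closed horoballs $B_p\subset\Hy^3$ centered at the vertices and invariant under all symmetries of the tessellation. We take them so small that $B_p$ meets only those tetrahedra and chords which have $p$ as a vertex. Write $\Pi^+$ for the union of a plane $\Pi$ and the horoballs at its vertices.

A point is \emph{thick} if it is not in the interior of any $B_p$. The group $G$ acts cocompactly on the set of thick points. The \emph{height} of a thick point is the height of any edge of a tetrahedron containing it, and is defined up to a bounded error. A geodesic of $\Hy^3$ is divided into \emph{thick arcs}, which are the components of its thick part, and \emph{excursions} into horoballs.

Let $\theta$ be rational. A \emph{$\theta$--geodesic} is a geodesic of $\Hy^3$ with endpoints $\kappa(a)$ and $\kappa(b)$, where $(a,b)$ does not cross $\lambda_\theta$. The axis of a non--peripheral, non--filling element of $F$ is a $\theta$--geodesic for some $\theta$.

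\begin{lem}\label{l:height}
There is a constant $C$, independent of $\theta$, such that the heights of any two thick points on a $\theta$--geodesic differ by at most $C$.
\end{lem}

\begin{proof}
After applying an element of $G$, we may assume that $\theta$ lies in a fixed compact set of directions containing no eigendirection. It suffices to bound the heights of the thick points in this case. If there is no bound, translate a sequence of thick points with diverging heights into a compact set. We obtain $\theta_i$--geodesics which all meet a compact set, and a subsequence of the $\theta_i$ converges to an eigendirection. The corresponding pairs $(a_i,b_i)$ subconverge to a pair $(a,b)$ with $\kappa(a)\ne\kappa(b)$. This contradicts Theorem~\ref{t:ct}~(1).
\end{proof}

We say that a thick arc \emph{follows} a chord $pq$ if it runs from $B_p$ to $B_q$ within distance one of the geodesic $pq$.

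\begin{lem}\label{l:follow}
For every $D$ there is a $K$ with the following property. Let $x$ be a thick point of a $\theta$--geodesic $\gamma$, and let $\Pi$ be a plane within distance $D$ of $x$. Suppose the segment of $\gamma$ of radius $K$ about $x$ lies within distance $D$ of $\Pi^+$. Then the thick arc through $x$ follows a chord of $\Pi$ of direction $\theta$.
\end{lem}

\begin{proof}
Suppose there are counterexamples $(\gamma_i,x_i,\Pi_i,\theta_i)$ with $K\to\infty$, where $\gamma_i$ comes from $(a_i,b_i)$. After translating by $G$ and passing to a subsequence, we may assume that $\Pi_i=\Pi$ is constant and that $x_i$, $\theta_i$, $a_i$ and $b_i$ converge. The limit of the $\gamma_i$ lies within distance $D$ of $\Pi^+$, so its endpoints belong to $\partial\Pi$. By Lemma~\ref{l:pair}, we have $a_i\to p$ and $b_i\to q$ for some chord $pq$ of $\Pi$. Hence the thick arc through $x_i$ follows $pq$ for large $i$.

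There are horodisks in $\Hy^2$ at $p$ and $q$ which are disjoint from the lifts of all simple closed geodesics. For large $i$, the geodesic $(a_i,b_i)$ meets both of them. So no leaf of $\lambda_{\theta_i}$ separates $p$ from $q$, and $pq$ has direction $\theta_i$. This is a contradiction.
\end{proof}

\section{A closed surface made of triangles and hexagons}\label{s:surface}
We now construct the surface. It depends on a large integer $R$. Let $n$ be an integer which is sufficiently large in terms of $R$, as specified in Subsection~\ref{ss:blocks}, and put $T=4Rn$.

\subsection{Hexagons and creases}
Consider the convex hexagons $P$ and $Q$ in the cusp diagram with the following corners:
\[
\begin{array}{lll}
P_1=(0,0),&P_2=(T+1,T+1),&P_3=(T+1,3T+1),\\
P_4=(1,4T+1),&P_5=(-T,3T),&P_6=(-T,T);\\[3pt]
Q_1=(1,1),&Q_2=(T,T),&Q_3=(T,3T),\\
Q_4=(0,4T),&Q_5=(1-T,3T+1),&Q_6=(1-T,T+1).
\end{array}
\]
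All of their angles are $2\pi/3$ in the horospherical metric. The corners numbered $2$ and $6$ are said to be \emph{aligned}, as are those numbered $3$ and $5$. These hexagons were chosen for two properties.
\begin{enumerate}
\item[(H1)] The heights of aligned corners differ by exactly one.
\item[(H2)] Two distinct boundary points of the same height, both more than one lattice step from the corners, lie on sides of different parity. These sides are either both vertical or both slanted.
\end{enumerate}

We arrange the twelve corners in six pairs, called \emph{creases}. Next to each corner we list the directions of the two sides leaving it.
\[
\begin{array}{ll|ll}
\multicolumn{2}{c|}{\text{height }0\bmod T}&\multicolumn{2}{c}{\text{height }1\bmod T}\\ \hline
P_1\ (\mathrm{NE},\mathrm{NW})&P_6\ (\mathrm{N},\mathrm{SE})&Q_1\ (\mathrm{NW},\mathrm{NE})&P_2\ (\mathrm{N},\mathrm{SW})\\
P_5\ (\mathrm{NE},\mathrm{S})&Q_2\ (\mathrm{N},\mathrm{SW})&P_3\ (\mathrm{NW},\mathrm{S})&Q_6\ (\mathrm{N},\mathrm{SE})\\
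Q_3\ (\mathrm{S},\mathrm{NW})&Q_4\ (\mathrm{SW},\mathrm{SE})&Q_5\ (\mathrm{S},\mathrm{NE})&P_4\ (\mathrm{SE},\mathrm{SW})
\end{array}
\]
In each crease, the first directions are matched as in Lemma~\ref{l:diagram}~(3), and so are the second directions. We call such a matched pair a \emph{flap}. A flap is \emph{upper} if both directions point up, \emph{lower} if both point down, and \emph{middle} otherwise. At each of the two heights there are two flaps of each type.

Take $n$ disjoint copies of the pair $P,Q$ with its creases, indexed by $0\le j<n$, and raise the $j$--th copy by $4Rj$. From now on, heights on the hexagons are read modulo $T$.

\subsection{Gluing in triangles}
We first splice the sides of the hexagons into closed curves. At a middle flap, join the side arriving from below to the side leaving upward. In each copy, pair each lower flap with an upper flap of the same height. For each such pair, join the two vertical sides to each other, and likewise the two slanted sides. The result is a finite covering of the circle $\R/T\Z$. Each component is either vertical or slanted and has a parity. Each of the four resulting types has total degree $4n$. We call a sheet of this covering over a short interval a \emph{strand}, and we identify the fibers over nearby heights by sliding along strands.

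\emph{Gluing data} consist of the following, for each $k\in\Z/T\Z$:
\begin{enumerate}
\item a bijection $\pi_k$, at height $k$, from the vertical strands of the parity of $k$ to the slanted strands of that parity;
\item an involution $\iota_k$ of those slanted strands, at height $k+1$, possibly with fixed points.
\end{enumerate}
We require that $\pi_{k+2}=\iota_k\pi_k$. We also require that the two splice points coming from a pair of lower and upper flaps are matched by the relevant $\pi_k$, and that the splice point of a middle flap is fixed by the relevant $\iota_k$.

Given gluing data, take one ideal triangle of level $k$ for each vertical strand $v$ in the domain of $\pi_k$. Assign its three ideal corners to the unit segments
\[v\text{ over }[k,k+2],\qquad \pi_k(v)\text{ over }[k,k+1],\qquad \pi_{k+2}(v)\text{ over }[k+1,k+2].\]
Every unit segment is used exactly once. Glue the top edge of this triangle to the bottom edge of the triangle of level $k+2$ on $v$. Glue its middle edge to that of the triangle of level $k$ on $\pi_k^{-1}\iota_k\pi_k(v)$. All gluings are made as in a plane, so that consecutive segments of a strand become consecutive corners. A fixed point of $\iota_k$ gives a middle edge which is folded onto itself, with a cone point of order two.

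The splice points lie at the ends of certain edges, which we call \emph{marked}. Cut along the marked edges. Each flap now corresponds to one free edge of a triangle. Glue together the two free edges belonging to each crease, as dictated by the corners of the hexagons. The resulting edge will also be called a crease. We obtain a punctured $2$--orbifold without boundary, and the links of its punctures are precisely the boundaries of the $2n$ hexagons.

\subsection{The choice of gluing data}\label{ss:blocks}
Let $A_\Pi$ be the stabilizer in $G_0$ of a plane $\Pi$. It acts simply transitively on the triangles of $\Pi$ of each level. Hence it acts simply transitively on the vertical vertices of $\Pi$, and also on the slanted ones. If $A\le A_\Pi$ has finite index $d$, then the edges of $\Pi/A$ define bijections $\pi_k$ and involutions $\iota_k$ on $d$ vertical and $d$ slanted strands, and these satisfy $\pi_{k+2}=\iota_k\pi_k$. We call this a \emph{block}. We use three kinds of blocks.
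\begin{enumerate}
\item A \emph{single block} has $A=A_\Pi$.
\item A \emph{double block} has $A=A_\Pi\cap F$, of index two. The half--turn of a tile exchanges the endpoints of each diagonal and does not lie in $F$. So the endpoints of every chord lie on two different strands of the block.
\item A \emph{marked block} is associated with an edge $e$ of $\Pi$. Here $A$ contains the stabilizer of $e$ in $A_\Pi$, which has order at most two. It contains none of the finitely many elements which send $e$ to a different edge joined to $e$ by a gallery of at most $R$ triangles of $\Pi$. Such a subgroup exists because $G_0$ is residually finite.
\end{enumerate}

The $j$--th \emph{window} consists of the heights within $R$ of $4Rj$. Only the $j$--th copy of $P,Q$ has corners at these heights. A strand over the window is \emph{marked} if it contains a splice point. By (H2), the unmarked strands come in pairs of \emph{opposite} strands, which face each other horizontally across a hexagon. Opposite strands have different parity, and there are at least $4(n-1)$ vertical pairs and at least $4(n-1)$ slanted pairs.

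We distribute the strands over the window into blocks, one strand at a time. An unmarked strand is \emph{fresh} if neither it nor its opposite has been used so far.
\begin{enumerate}
\item[(a)] For each of the eight marked edges, take a marked block whose edge $e$ has the required height and lies in a plane of the required parity. Put the marked strand or strands at the ends of $e$, and fill the rest of the block with fresh strands. These blocks form \emph{layer $0$}.
\item[(b)] For $i=0,1,2,3$ in turn, consider each strand which entered layer $i$ as a fresh strand. Put its opposite in a new double block, and complete this block with three fresh strands. These blocks form \emph{layer $i+1$}.
\item[(c)] Put the remaining strands in single blocks.
\end{enumerate}
The number of strands used in (a) and (b) depends only on $R$, and we choose $n$ so large that fresh strands never run out. Step (c) is possible because a block uses equally many vertical and slanted strands, all of the same parity.

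This prescribes the gluing data over each window. Every permutation of a finite set is a product of two involutions, so the data extend across the gaps between the windows. We fix such an extension.

A gallery of at most $R/3$ triangles starting at a crease stays within the window. Thus the choice of the marked blocks gives the following property.
\begin{enumerate}
\item[(S)] No non--backtracking gallery of at most $R/3$ triangles leads from a crease to a crease. Every triangle of a gallery of this length starting at a crease belongs to layer $0$.
\end{enumerate}

\subsection{The developing map}
The \emph{prism} over a hexagon is the convex subset of a horoball swept out by the rays from the hexagon, placed on the horosphere, to the center of the horoball. Attach to each puncture of our orbifold the corresponding prism, along the walls of the prism. Let $Z$ be a component of the resulting space, with its path metric. It deformation retracts onto the union $\Sigma$ of the truncated triangles and the hexagons. This is a closed $2$--orbifold. Its Euler characteristic is negative, since more than six triangles meet at every puncture. Let $H$ be its orbifold fundamental group, and let $\tilde Z$ be the orbifold universal cover of $Z$.

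Send one triangle of $\tilde Z$ to a triangle of the tessellation of the same level modulo $T$. There is a unique way to continue this map across an edge so that the corners of the next triangle appear in the cusp diagrams in the directions of their assigned segments. Indeed, the conditions at the two ends of the edge agree by Lemma~\ref{l:diagram}~(3) and the choice of the creases. The link of a puncture develops onto a translate of the boundary of its hexagon. In particular it closes up, and the map extends over the prism. We obtain a map
\[\dev\colon\tilde Z\to\Hy^3\]
which preserves heights modulo $T$. Since $G$ preserves directions and acts simply transitively on the triangles of each parity, $\dev$ is equivariant for a homomorphism $H\to G$.

A \emph{wedge} is a union of two half--planes, each contained in a plane, which meet along an edge at the angle $2\pi/3$. A \emph{model} is one of the following subsets of $\Hy^3$, with its path metric:
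\begin{enumerate}
\item a prism;
\item a plane $W$, together with one of the two halves of $B_p$ for each vertex $p$ of $W$;
\item a wedge $W$, together with the sector of angle $2\pi/3$ in $B_p$ for each end $p$ of its edge, and one half of $B_p$ for every other vertex $p$ of $W$.
\end{enumerate}

\begin{lem}\label{l:model}
The inclusions of the models into $\Hy^3$ are quasi--isometric embeddings with uniform constants. For each $\rho$ and all sufficiently large $R$, the map $\dev$ identifies every ball of radius $\rho$ in $\tilde Z$ with a ball in a model.
\end{lem}

\begin{proof}
Prisms, half--horoballs and sectors are convex. Planes and wedges are uniformly bi-Lipschitz embedded, and hence uniformly quasiconvex. Suppose $x$ and $y$ are points of a model lying in distinct horoballs $B_p$ and $B_q$. The hyperbolic geodesic from $x$ to $y$ passes uniformly close to the two points where the geodesic $pq$ meets $\partial B_p$ and $\partial B_q$. These are uniformly close to points $x'\in W\cap B_p$ and $y'\in W\cap B_q$. We can travel in the model from $x$ to $x'$ in a convex piece, then to $y'$ in $W$, and then to $y$ in a convex piece. The length of this path is bounded by a fixed affine function of $d(x,y)$. The case where $x$ or $y$ lies in $W$ is the same, with one piece omitted.

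A ball of radius $\rho$ which misses the preimage $\tilde\Sigma$ of $\Sigma$ lies in a prism. So, after doubling $\rho$, we may assume the center is in $\tilde\Sigma$. A path of length at most $\rho$ from the center projects to a path in $\tilde\Sigma$ of length at most $\rho e^\rho$. The sides of the hexagons become arbitrarily long as $R$ grows, and by (S) the creases become arbitrarily far apart. So for large $R$, these paths explore only the interior of one hexagon, or a region of a plane or of a wedge together with the adjacent parts of the prisms. This is a region of a model.
\end{proof}

\begin{prop}\label{p:qi}
For all sufficiently large $R$, the map $\dev$ is injective, and it is a quasi--isometric embedding with constants independent of $R$. Distinct prisms are sent into distinct horoballs. The homomorphism $H\to G$ is injective, and every infinite order element of $H$ is loxodromic.
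\end{prop}

\begin{proof}
By Lemma~\ref{l:model}, geodesics of $\tilde Z$ are sent to local quasigeodesics, with fixed constants and on a scale which tends to infinity with $R$. By the local--to--global principle \cite[Chapter~3]{CDP}, they are uniform quasigeodesics for large $R$. Two points with the same image are therefore uniformly close, and they coincide by Lemma~\ref{l:model}. Rays going up distinct prisms diverge in $\tilde Z$, so their images cannot be asymptotic.

The injectivity of $H\to G$ follows from that of $\dev$. The hexagons have bounded diameter for fixed $R$, so $\tilde\Sigma$ is quasi--isometrically embedded in $\tilde Z$. Hence the orbit map $H\to\Hy^3$ is a quasi--isometric embedding, which proves the last claim.
\end{proof}

We identify $\tilde Z$ with its image in $\Hy^3$, and $H$ with its image in $G$.

\section{The surface carries no non--filling loop}
\begin{prop}\label{p:fill}
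If $R$ is sufficiently large, then every nontrivial element of $H\cap F$ fills the punctured torus.
\end{prop}

Suppose that some nontrivial element of $H\cap F$ does not fill. It is loxodromic by Proposition~\ref{p:qi}, and its axis $\gamma$ is a $\theta$--geodesic for some rational $\theta$. There are infinitely many thick arcs in both directions along $\gamma$. We will reach a contradiction for large $R$.

In this section, \emph{bounded} means bounded independently of $R$ and $\gamma$, and \emph{near} means within bounded distance. By Proposition~\ref{p:qi}, the whole of $\gamma$ is near $\tilde Z$. By the same proposition and Lemma~\ref{l:model}, in any bounded region of $\Hy^3$ the set $\tilde Z$ agrees with a model once $R$ is large. The distances between the thick parts of distinct creases tend to infinity with $R$.

\subsection{Ordinary arcs}
A geodesic through a thick point leaves a bounded neighborhood of any one horoball within bounded time, in at least one direction. So every thick point $x$ of $\gamma$ is near a triangle of $\tilde Z$. If $x$ is sufficiently far from the thick parts of all creases, then a large neighborhood of $x$ in $\tilde Z$ agrees with a model of the second kind, and Lemma~\ref{l:follow} applies. We can therefore choose a constant $K_1$, independent of $R$, with the following property. If $x$ is farther than $K_1$ from the thick part of every crease, then the thick arc through $x$ follows a chord of direction $\theta$ in a tile of $\tilde Z$. Moreover, the ends of this chord are more than three lattice steps from the corners of their hexagons.

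We call a thick arc \emph{ordinary} if it contains such a point, and \emph{special} otherwise. A special arc lies near the thick part of a single crease. All thick arcs of $\gamma$ have bounded length.

\begin{lem}\label{l:three}
Between two consecutive ordinary arcs, $\gamma$ crosses a hexagon horizontally. There are never four consecutive ordinary arcs.
\end{lem}

\begin{proof}
The chords followed by two consecutive ordinary arcs have a common endpoint $p$. They are distinct, since $\gamma$ meets each horoball in a connected set. They are parallel, so they end at the same height on the boundary of the hexagon at $p$. This is the first claim.

By (H2), the planes of $\tilde Z$ containing these chords have different parity, and $p$ is either vertical in both or slanted in both. By \eqref{e:chords}, a chord at a vertical vertex of an even plane is never parallel to a chord at a vertical vertex of an odd plane. So $p$ is slanted in both.

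Now suppose there are four consecutive ordinary arcs. The second and third chords have only slanted endpoints, so they are middle edges. They are parallel and lie in planes of different parity, which contradicts \eqref{e:chords}.
\end{proof}

In particular, $\gamma$ has a special arc. Suppose its crease comes from the $j$--th copy of $P,Q$. By Lemma~\ref{l:height}, all thick points of $\gamma$ have height within a bounded distance of a single integer congruent to $4Rj$ modulo $T$. So all triangles near these points belong to the $j$--th window. Blocks and layers will refer to this window.

\subsection{Jumps}
Consider an excursion of $\gamma$ into a horoball $B_p$. If $B_p$ contains no prism of $\tilde Z$, then it is disjoint from $\tilde Z$, and the excursion is bounded. For the same reason, both ends of a sufficiently long excursion are near the prism in $B_p$. As these ends are also near triangles, they are near the boundary of its hexagon. Their heights differ by a bounded amount, and they are within a bounded distance of $4Rj$ modulo $T$.

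At such heights, the width of a hexagon is either bounded or at least $R$. The first case occurs only near the top or bottom corner of a hexagon of the $j$--th copy. Hence an excursion is either bounded, or it is a \emph{jump} of one of the following two kinds:
\begin{enumerate}
\item a \emph{strand jump}, whose ends are near two opposite unmarked strands;
\item a \emph{corner jump}, whose ends are near two aligned corners.
\end{enumerate}
The lengths of jumps tend to infinity with $R$. We call the components of the complement of the jumps in $\gamma$ \emph{stretches}.

Every stretch has bounded length. Indeed, by Lemma~\ref{l:three}, successive special arcs in a stretch are a bounded distance apart. So all special arcs of the stretch are near the same crease. At most three ordinary arcs precede the first of them, and at most three follow the last. A stretch without special arcs contains at most three thick arcs.

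\begin{lem}\label{l:exit}
Some stretch near a crease is adjacent to a strand jump.
\end{lem}

\begin{proof}
Suppose a stretch near a crease $pq$ is adjacent to two corner jumps. Since no other crease is nearby, these jumps take place in $B_p$ and $B_q$, one in each. Then $\gamma$ penetrates deeply into both horoballs, so it stays close to the geodesic $pq$ for a long time. By Lemma~\ref{l:follow}, the crease $pq$ has direction $\theta$.

Now start with a stretch containing a special arc. If it is adjacent to two corner jumps, then its crease has direction $\theta$. The next stretch is near a second crease, whose height differs by one from that of the first, by (H1). The second crease does not have direction $\theta$, so the second stretch is adjacent to a strand jump.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fill}]
Start at the stretch given by Lemma~\ref{l:exit}, and travel along $\gamma$ through the strand jump. By (S), this jump leaves from an unmarked strand of layer $0$. So it arrives at a strand of layer $1$.

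Suppose that $\gamma$ has just jumped from layer $i-1$ to layer $i$, where $1\le i\le4$. By (S), the stretch which begins here is far from all creases, so its thick arcs are ordinary. Two consecutive ordinary arcs in this stretch would be separated by a bounded excursion crossing a hexagon, by Lemma~\ref{l:three}. That happens only near a top or bottom corner, and hence near a crease. So the stretch is a single ordinary arc.

This arc follows a chord of a double block of layer $i$, starting on the strand at which $\gamma$ arrived. It ends on a different strand of the block, which is one of the three strands that were added as fresh strands. The next jump leads to the opposite of that strand, and if $i\le3$, this lies in layer $i+1$.

We have found four consecutive ordinary arcs, in the layers $1$, $2$, $3$ and $4$. This contradicts Lemma~\ref{l:three}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:eight}]
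Take $R$ large. The group $H$ has a finite index subgroup which is a surface group and which lies in the figure--eight knot group. This subgroup has the required properties by Propositions~\ref{p:qi} and~\ref{p:fill}.
\end{proof}

\section{Convex cocompact subgroups of $\Mod(S)$}\label{s:other}
\subsection{Complexity two}
\begin{prop}\label{p:two}
The groups $\Mod(S_{1,2})$ and $\Mod(S_{0,5})$ contain convex cocompact surface groups.
\end{prop}

\begin{proof}
Let $H_1\le\Mod(S_{1,2})$ be the surface group given by Theorem~\ref{t:eight}, and let $1\ne h\in H_1$. If $h\in F$, then $h$ is the point--push along a filling loop, and it is pseudo-Anosov by Kra's theorem \cite{Kra}.

Otherwise, $h$ projects to a nonzero power of $f$. Suppose that a nonzero power of $h$ preserves an essential simple closed curve $c$ on $S_{1,2}$. No nonzero power of $f$ preserves a rational direction, so $c$ becomes inessential when the second puncture is forgotten. Thus $c$ bounds a disk containing both punctures, and the power of $h$ preserves the arc joining them in this disk. Lifting the arc, we see that this power fixes a vertex. This is impossible, since a loxodromic element of a discrete group does not fix a parabolic point.

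So $H_1$ is purely pseudo-Anosov, and it is convex cocompact by Theorem~\ref{t:dkl}. The hyperelliptic involution exchanging the punctures gives a homomorphism $\Mod(S_{1,2})\to\Mod(S_{0,5})$ with finite kernel, together with an equivariant isometry of Teichm\"uller spaces. The image of $H_1$ is the required subgroup of $\Mod(S_{0,5})$.
\end{proof}

\subsection{Branched covers}
Let $\bar S$ be the closed surface obtained by filling in the punctures of $S$, and let $Y\subset S^2$ consist of five points. Consider a cover $\bar S\to S^2$ which is branched only over $Y$. We call it \emph{admissible} if every puncture of $S$ lies over $Y$, and every unramified point over $Y$ is a puncture. The next lemma is standard.

\begin{lem}\label{l:lift}
If $S$ has an admissible cover, then $\Mod(S)$ contains a convex cocompact surface group.
\end{lem}

\begin{proof}
A quadratic differential with at most simple poles on $Y$ pulls back to one whose poles are simple and lie at the punctures of $S$. So pulling back complex structures embeds the Teichm\"uller space of $S_{0,5}$ isometrically into that of $S$, and it takes geodesics to geodesics.

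Let $H_2\le\Mod(S_{0,5})$ be a convex cocompact surface group, and let $\tilde Y$ be the preimage of $Y$. The lifts of elements of $H_2$ which fix $\tilde Y$ pointwise form a subgroup of $\Mod(\bar S\setminus\tilde Y)$. It maps to $H_2$ with finite kernel and finite index image. Since mapping class groups are virtually torsion--free, a finite index subgroup $H_3\le H_2$ lifts isomorphically. The embedding of Teichm\"uller spaces is equivariant for the induced homomorphism $H_3\to\Mod(S)$. Hence this homomorphism is injective, and its image has a quasiconvex orbit.
\end{proof}

\begin{lem}\label{l:covers}
Every surface $S_{g,n}$ with $\xi(S_{g,n})\ge2$ has an admissible cover.
\end{lem}

\begin{proof}
A cover of genus $g$ with $u$ unramified and $r$ ramified points over $Y$ serves for all $n$ with $u\le n\le u+r$. Assume that $0,\infty\in Y$.

For $g=0$, use the identity if $n=5$. For $n\ge6$, use $z\mapsto z^d$ with $d\ge2$, for which $(u,r)=(3d,2)$.

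For $g\ge1$, choose $d$ with $3d\ge2g+2$. Compose $z\mapsto z^d$ with a double cover branched over $2g+2$ of its $3d$ unramified points over $Y$. Then $(u,r)=(6d-4g-4,\,2g+6)$. As $d$ varies, this accounts for every $n\ge4$.

For $g=1$ and $n\in\{2,3\}$, use the double cover branched over four points of $Y$, for which $(u,r)=(2,4)$. Finally, let $\alpha,\beta$ be a basis of $(\Z/2\Z)^2$. The regular cover with local monodromies $\alpha,\alpha,\alpha,\beta,\alpha+\beta$ has genus two and $(u,r)=(0,10)$. Its unbranched covers account for $g\ge2$ and $n\le3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Lemmas~\ref{l:lift} and~\ref{l:covers} show that (1) implies (2). A torsion--free convex cocompact subgroup is purely pseudo-Anosov, so (2) implies (3). If $\xi(S)\le1$, then $\Mod(S)$ is virtually free, and all of its torsion--free subgroups are free. So (3) implies (1).
\end{proof}

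\begin{proof}[Proof of Corollary~\ref{c:main}]
A convex cocompact surface subgroup of $\Mod(S_g)$ is the monodromy group of an $S_g$--bundle over a closed surface. The fundamental group of the total space is word--hyperbolic by Subsection~\ref{ss:cc}. This proves (1).

The pure braid group on $n$ strands is the direct product of its center with $\PMod(S_{0,n+1})$, and $\xi(S_{0,n+1})\ge2$ when $n\ge4$. So (2) follows from Theorem~\ref{t:main}, after passing to a finite index subgroup.
\end{proof}

\end{document}
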